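\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,bm,cite}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Isospectral surfaces of genus one from multi-layered structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
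Closed surfaces that are isospectral but not isometric are known in every genus at least two. We settle the case of genus one. First, we use Dirichlet-to-Neumann maps to reduce the eigenvalue problem of a structure with $N$ identical layers to an $N\times N$ cyclic tridiagonal matrix, which does not change when each layer is reflected in place. We deduce that every conformal class on the two-torus contains arbitrarily large families of smooth, rotationally symmetric, isospectral metrics, arbitrarily $C^\infty$-close to the flat one. Their universal covers are pairwise non-isometric, so they do not come from Sunada's method. The construction also applies to the Klein bottle, the annulus and the M\"obius band. Finally, we realize such tori as embedded surfaces in the round three-sphere, show that three identical layers suffice while two do not, and obtain a continuum of isospectral two-phase membranes.
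\end{abstract}

\section{Introduction}

Since the work of Milnor \cite{Milnor} and Kac \cite{Kac}, a basic problem of spectral geometry has been to decide which manifolds carry non-isometric metrics with the same Laplace spectrum. For closed surfaces, the first examples were found by Vign\'eras \cite{Vigneras}. Sunada's covering method \cite{Sunada} then lowered the genus step by step. Buser \cite{Buser86} treated genus $5$ and every genus at least $7$, Brooks and Tse \cite{BT} treated genera $3$, $4$ and $6$, and Barden and Kang \cite{BK} reached genus $2$. An orbifold version of the method gave isospectral plane domains \cite{GWW}. Manifolds obtained by Sunada's method have a common Riemannian cover. Closed examples without such a cover were found by Gordon \cite{Gordon}, and by Schueth \cite{Schueth} in dimension four, by methods which do not apply to surfaces.

For the two-torus and for surfaces of revolution, the known results point towards rigidity. A flat two-torus is determined by its spectrum \cite{BGM}. Spheres of revolution are determined within suitable classes, under a mirror symmetry \cite{BH} or under analyticity and non-degeneracy assumptions \cite{Zelditch}. The work closest to ours is that of Henheik, Kaloshin, Li and Vig \cite{HKLV}, who prove deformation rigidity results for generic Liouville metrics $(f(x)+h(y))(\dd x^2+\dd y^2)$ on the torus. They also observe that sliding parallel non-flat strips across a flat torus preserves the lengths of closed geodesics, and for two strips they expect it to change the Laplace spectrum \cite[Example 1.6]{HKLV}. As for the size of isospectral sets, on a closed surface they are compact \cite{OPS}. For hyperbolic surfaces their cardinality is bounded in terms of the genus \cite{BuserBook}, and the large families of \cite{BGG} have large genus. To our knowledge, the following questions have remained open.
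\begin{enumerate}
\item Are there smooth isospectral non-isometric metrics on the two-torus?
\item Are there isospectral closed surfaces with no common Riemannian cover?
\item Does some fixed closed surface carry arbitrarily large isospectral families?
\end{enumerate}

Our main result, Theorem \ref{main}, answers all three affirmatively, in every conformal class of the torus. The simplest example is explicit. Let $b(x)=(1+x)\ee^{-1/(x(1-x))}$ for $0<x<1$ and $b(x)=0$ otherwise. For $0\le x\le 9$, put
\begin{equation}\label{example}
f_1(x)=1+b(x)+b(x-2)+b(x-5),\qquad f_2(x)=1+b(x)+b(x-3)+b(x-5).
\end{equation}
Then $f_1(x)(\dd x^2+\dd y^2)$ and $f_2(x)(\dd x^2+\dd y^2)$ are isospectral non-isometric metrics on $(\RR/9\ZZ)\times(\RR/\ZZ)$.

A reduction similar to ours appears in the study of nested acoustic resonators by Deng, Kong, Liu and Zhu \cite{DKLZ}, which builds on the Dirichlet-to-Neumann (DtN) approach of \cite{FA}. They separate variables, replace each gap between two layers by its $2\times2$ DtN matrix, and describe $N$ high-contrast layers by an $N\times N$ tridiagonal capacitance matrix. Frequency-dependent versions appear in \cite{ALLS}. In \cite{DKLZ} one unknown per layer is enough because the field is almost constant in each layer. Here we obtain one unknown per layer exactly, without any contrast assumption, by replacing the layer with a thin sheet at a frequency-dependent position. This device is classical in waveguide engineering \cite{Marcuvitz}. Reflecting every layer moves all the sheets by the same distance, and so leaves the tridiagonal matrix unchanged.

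Two further classical ideas are close to the argument. The invariance just described is a form of the fact that a word in two matrices of $\mathrm{SL}_2$ has the same trace as the reversed word. Such identities were studied by Horowitz \cite{Horowitz} and applied to length spectra by Randol \cite{Randol}. Our iteration of the reflection parallels the construction of homometric sets by reflecting one factor of a convolution \cite{RS}.

Section \ref{sec2} introduces the multi-layered metrics and determines their isometries. In Section \ref{sec3} we characterize the eigenvalues, first by separation of variables and then by a tridiagonal matrix, and prove the invariance under reflection. The isospectral families are constructed in Section \ref{sec4}. Section \ref{sec5} treats surfaces of revolution, structures with two layers, and structures with infinitely many layers. Section \ref{sec6} records what remains open.

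\section{Multi-layered metrics on surfaces of Euler characteristic zero}\label{sec2}

\subsection{Problem setting}

Let $F$ be a circle or a compact interval, with arclength coordinate $y$ and length $|F|$. Let $\varphi$ be an isometry of $F$ and let $L>0$. We consider
\begin{equation}\label{surface}
M=(\RR\times F)\big/\big((x,y)\sim(x+L,\varphi(y))\big),\qquad g_0=\dd x^2+\dd y^2 .
\end{equation}
When $F$ is a circle, rotations $\varphi$ give all flat tori and reflections give all flat Klein bottles. When $F$ is an interval, we obtain all flat annuli and M\"obius bands with geodesic boundary. By uniformization, every conformal class on these four surfaces contains such a metric.

A \emph{profile} of thickness $d>0$ is a bounded measurable function $b\ge0$ on $\RR$ which vanishes outside $[0,d]$. We call it \emph{regular} if $b\in C^\infty(\RR)$ and $b>0$ on $(0,d)$. Its reflection is
\[
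\check b(x)=b(d-x).
\]
A \emph{gap vector} is $\bm t=(t_1,\ldots,t_N)$ with $t_j>0$ and $Nd+t_1+\cdots+t_N=L$. We extend it by $t_{j+N}=t_j$ and set
\[
x_1=0,\qquad x_{j+1}=x_j+d+t_j,\qquad D_j=(x_j,x_j+d),\qquad j\in\ZZ .
\]
The $D_j$ are the layers, and $t_j$ is the length of the gap between $D_j$ and $D_{j+1}$. Fix a smooth function $h\ge0$ on $F$ with $h\circ\varphi=h$. The main case is $h=0$. Define
\begin{equation}\label{metric}
f_{b,\bm t}(x)=1+\sum_{j\in\ZZ}b(x-x_j),\qquad g_{b,\bm t}=\big(f_{b,\bm t}(x)+h(y)\big)(\dd x^2+\dd y^2).
\end{equation}
Since $f_{b,\bm t}$ is $L$-periodic, $g_{b,\bm t}$ is a metric on $M$. It is smooth when $b$ is. The eigenvalue equation for its Laplace--Beltrami operator is
\begin{equation}\label{eigen}
-\partial_x^2u-\partial_y^2u=\lambda\big(f_{b,\bm t}(x)+h(y)\big)u\quad\text{on }M .
\end{equation}
We understand \eqref{eigen} weakly in $H^1(M)$, with the Dirichlet or the Neumann condition if $\partial M\ne\emptyset$.

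\begin{defn}
Two metrics are \emph{isospectral} if they have the same eigenvalues with the same multiplicities. If $\partial M\neq\emptyset$, we require this for both the Dirichlet and the Neumann problem.
\end{defn}

\subsection{Isometries}

The universal cover $\widetilde M$ is the plane or a strip, and we lift all functions to it. We write $\osc f=\max f-\min f$.

\begin{lem}\label{isom}
Let $f_1,f_2$ be smooth non-constant periodic functions with $\min f_1=\min f_2=1$, and assume that $\osc f_1\ne\osc h$. Every isometry
\[
\Phi:\big(\widetilde M,(f_1(x)+h(y))g_0\big)\to\big(\widetilde M,(f_2(x)+h(y))g_0\big)
\]
has the form $\Phi(x,y)=(\pm x+c,\pm y+c')$, with independent signs. Moreover, $f_2(\pm x+c)=f_1(x)$ and $h(\pm y+c')=h(y)$.
\end{lem}

\begin{proof}[\bf Proof]
The map $\Phi$ is holomorphic or antiholomorphic in $x+\ii y$. If $\widetilde M$ is a strip, $\Phi$ permutes the boundary lines, and repeated Schwarz reflection extends $\Phi$ and $\Phi^{-1}$ to the plane. In both cases we obtain a conformal or anticonformal bijection of $\CC$, which is a similarity of some ratio $\rho>0$. Writing $\Phi=(X,Y)$, we have
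\begin{equation}\label{isomeq}
\rho^2\big(f_2(X)+h(Y)\big)=f_1(x)+h(y).
\end{equation}
Taking minima gives $\rho=1$, so the linear part $(O_{ij})$ of $\Phi$ is orthogonal.

For a strip, $O$ is diagonal because $\Phi$ preserves the strip. For the plane, apply $\partial_x\partial_y$ to \eqref{isomeq} and use $O_{21}O_{22}=-O_{11}O_{12}$. This gives
\[
O_{11}O_{12}\big(f_2''(X)-h''(Y)\big)=0\quad\text{for all }(X,Y)\in\RR^2 .
\]
The function $f_2''$ is not constant, since $f_2$ is periodic and non-constant. Hence $O_{11}O_{12}=0$, and $O$ is diagonal or antidiagonal. In the antidiagonal case, fixing $y$ in \eqref{isomeq} gives $\osc f_1=\osc h$, which is excluded.

Thus $O$ is diagonal. By \eqref{isomeq}, $f_2(\pm x+c)-f_1(x)=h(y)-h(\pm y+c')$ is a constant. It is zero because $\min f_1=\min f_2$.
\end{proof}

\section{Eigenvalues of multi-layered structures}\label{sec3}

\subsection{A first characterization by separation of variables}

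Let $q$ be a bounded real function vanishing outside $[0,d]$, and let $\theta\in\RR$. We denote by $H_\theta(q,\bm t)$ the self-adjoint Hill operator
\begin{equation}\label{hill}
H_\theta(q,\bm t)\,v=-v''+\sum_{j\in\ZZ}q(x-x_j)\,v,\qquad v(x+L)=\ee^{\ii\theta}v(x).
\end{equation}

Fix $\lambda\in\RR$. The operator $-\partial_y^2-\lambda h$ on $F$, with the chosen boundary condition, is self-adjoint with compact resolvent. It commutes with the unitary map $\psi\mapsto\psi\circ\varphi$. Hence $L^2(F)$ has an orthonormal basis $(\psi_m)_{m\ge1}$ such that
\[
-\psi_m''-\lambda h\psi_m=\mu_m\psi_m,\qquad \psi_m\circ\varphi=\ee^{-\ii\theta_m}\psi_m,\qquad \mu_m\to+\infty .
\]
The real numbers $\mu_m$ and $\theta_m$ do not depend on $b$ or $\bm t$.

\begin{prop}\label{first}
The space of solutions of \eqref{eigen} has dimension
\begin{equation}\label{mult}
\sum_{m\ge1}\dim\ker\big(H_{\theta_m}(-\lambda b,\bm t)-(\lambda-\mu_m)\big).
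\end{equation}
\end{prop}

\begin{proof}[\bf Proof]
Lift a solution to $\RR\times F$ and expand it as $u=\sum_m v_m(x)\psi_m(y)$. The identification in \eqref{surface} is equivalent to $v_m(x+L)=\ee^{\ii\theta_m}v_m(x)$ for all $m$. Testing \eqref{eigen} against $\chi(x)\psi_m(y)$ with $\chi\in C_c^\infty(\RR)$ gives
\[
-v_m''-\lambda(f_{b,\bm t}-1)v_m=(\lambda-\mu_m)v_m .
\]
So $v_m$ lies in the $m$-th kernel in \eqref{mult}. Only finitely many of these kernels are nontrivial, since $H_\theta(-\lambda b,\bm t)\ge-|\lambda|\|b\|_\infty$ and $\mu_m\to+\infty$. Conversely, each $v_m$ in the $m$-th kernel gives the solution $v_m(x)\psi_m(y)$ of \eqref{eigen}.
\end{proof}

\subsection{A second characterization by the DtN approach}

We now study the equation $H_\theta(q,\bm t)v=k^2v$ for a fixed $k>0$. Write $V=(v,v'/k)^T$ for the Cauchy data. Across an interval of length $s$ on which the potential vanishes, $V$ is multiplied by the rotation
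\[
R(s)=\begin{pmatrix}\cos ks&\sin ks\\-\sin ks&\cos ks\end{pmatrix}.
\]
Across a layer it is multiplied by a real matrix $T_q$, which is the same for all layers. Constancy of the Wronskian gives $\det T_q=1$. We also use the matrix
\[
J(\gamma)=\begin{pmatrix}1&0\\ \gamma&1\end{pmatrix},
\]
which describes a thin sheet across which $v$ is continuous and $v'$ jumps by $k\gamma v$. The next lemma says that a layer acts as a sheet between two free intervals, and that reflecting the layer only exchanges these intervals.

\begin{lem}\label{sheet}
Let $\check q(x)=q(d-x)$. There are $\gamma\in\RR$ and $s_+,s_-\ge0$, depending on $q$ and $k$, such that
\begin{equation}\label{factor}
T_q=R(s_+)J(\gamma)R(s_-),\qquad T_{\check q}=R(s_-)J(\gamma)R(s_+).
\end{equation}
\end{lem}

\begin{proof}[\bf Proof]
The two singular values of $T_q$ have product $1$. By continuity, there is a unit vector $\bm e\in\RR^2$ with $|T_q\bm e|=1$. Let $\bm e_2=(0,1)^T$ and choose $s_\pm\ge0$ with
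\[
R(s_-)\bm e=\bm e_2,\qquad R(s_+)\bm e_2=T_q\bm e .
\]
The matrix $R(-s_+)T_qR(-s_-)$ fixes $\bm e_2$ and has determinant $1$. It therefore equals $J(\gamma)$ for some $\gamma$, which proves the first identity.

If $v$ solves $-v''+qv=k^2v$ on $[0,d]$, then $v(d-x)$ solves the same equation with $\check q$. Hence $T_{\check q}=ST_q^{-1}S$, where $S=\diag(1,-1)$. Since $SR(s)^{-1}S=R(s)$ and $SJ(\gamma)^{-1}S=J(\gamma)$, the second identity follows from the first.
\end{proof}

The effective distances between consecutive sheets are
\begin{equation}\label{ell}
\ell_j=t_j+s_++s_- .
\end{equation}
If $\sin k\ell_j\ne0$, put $\alpha_j=\cot k\ell_j$ and $\beta_j=1/\sin k\ell_j$. The DtN map of a free interval of length $\ell_j$ is then
\begin{equation}\label{dtn}
\frac1k\begin{pmatrix}-v'(0)\\ v'(\ell_j)\end{pmatrix}
=\begin{pmatrix}\alpha_j&-\beta_j\\-\beta_j&\alpha_j\end{pmatrix}
\begin{pmatrix}v(0)\\ v(\ell_j)\end{pmatrix}.
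\end{equation}
Assembling these blocks gives the counterpart of the capacitance matrix of \cite{DKLZ}:
\begin{equation}\label{cap}
\mathcal C_\theta(k)=\begin{pmatrix}
\gamma+\alpha_N+\alpha_1&-\beta_1&&-\ee^{-\ii\theta}\beta_N\\
-\beta_1&\gamma+\alpha_1+\alpha_2&\ddots&\\
&\ddots&\ddots&-\beta_{N-1}\\
-\ee^{\ii\theta}\beta_N&&-\beta_{N-1}&\gamma+\alpha_{N-1}+\alpha_N
\end{pmatrix}.
\end{equation}
For $N\le2$, entries which fall in the same position are added. We also record the tridiagonal system as a first-order recurrence, which stays valid at the poles of \eqref{dtn}.

\begin{prop}\label{second}
The space $\ker(H_\theta(q,\bm t)-k^2)$ is isomorphic to the space of sequences $(Z_j)_{j\in\ZZ}$ in $\CC^2$ with
\begin{equation}\label{rec}
Z_{j+1}=R(\ell_j)J(\gamma)Z_j,\qquad Z_{j+N}=\ee^{\ii\theta}Z_j .
\end{equation}
If $\sin k\ell_j\neq0$ for all $j$, this space is isomorphic to $\ker\mathcal C_\theta(k)$. The same system \eqref{rec} and the same matrix \eqref{cap} describe $\ker(H_\theta(\check q,\bm t)-k^2)$.
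\end{prop}

\begin{proof}[\bf Proof]
Elements of the kernel correspond bijectively to sequences $V(x_j)$ with
\[
V(x_{j+1})=R(t_j)T_qV(x_j),\qquad V(x_{j+N})=\ee^{\ii\theta}V(x_j).
\]
Put $Z_j=R(s_-)V(x_j)$. By \eqref{factor}, the first relation becomes $Z_{j+1}=R(s_-)R(t_j)R(s_+)J(\gamma)Z_j$, so we obtain \eqref{rec}. For $\check q$, the numbers $s_+$ and $s_-$ are exchanged. This changes neither $\gamma$ nor $\ell_j$.

Now write $Z_j=(z_j,p_j)^T$ and assume that no $\sin k\ell_j$ vanishes. By \eqref{dtn}, the recurrence is equivalent to
\[
-p_j-\gamma z_j=\alpha_jz_j-\beta_jz_{j+1},\qquad p_{j+1}=-\beta_jz_j+\alpha_jz_{j+1}.
\]
The second equation determines $(p_j)$ from $(z_j)$. Substituting it in the first gives
\[
-\beta_{j-1}z_{j-1}+(\gamma+\alpha_{j-1}+\alpha_j)z_j-\beta_jz_{j+1}=0 .
\]
Together with $z_{j+N}=\ee^{\ii\theta}z_j$, this is the system $\mathcal C_\theta(k)(z_1,\ldots,z_N)^T=0$.
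\end{proof}

\subsection{Invariance under reflection of the layers}

Proposition \ref{second} compares the positive eigenvalues. The remaining ones are handled by analytic continuation.

\begin{prop}\label{hilliso}
For every $\theta\in\RR$, the operators $H_\theta(q,\bm t)$ and $H_\theta(\check q,\bm t)$ have the same eigenvalues with the same multiplicities.
\end{prop}

\begin{proof}[\bf Proof]
For $E\in\CC$, let $P_q(E)$ be the matrix which maps $(v,v')(0)$ to $(v,v')(L)$ for solutions of $-v''+\sum_jq(x-x_j)v=Ev$. It is entire in $E$ and has determinant $1$. For $E=k^2>0$, the proof of Proposition \ref{second} shows that $P_q(E)$ and $P_{\check q}(E)$ are both conjugate to
\[
R(\ell_N)J(\gamma)\cdots R(\ell_1)J(\gamma).
\]
Hence $\tr P_q(E)=\tr P_{\check q}(E)$ for $E>0$, and therefore for all $E\in\CC$.

Let $\theta\notin\pi\ZZ$. Then $E$ is an eigenvalue of $H_\theta(q,\bm t)$ exactly when $\tr P_q(E)=2\cos\theta$. It is simple, because $P_q(E)$ then has the two distinct eigenvalues $\ee^{\pm\ii\theta}$. The same holds for $\check q$, which proves the claim for these $\theta$.

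Finally, $H_\theta(q,\bm t)$ is unitarily equivalent to $(-\ii\partial_x+\theta/L)^2+\sum_jq(x-x_j)$ acting on $L$-periodic functions. By the min--max principle, its ordered eigenvalues are continuous in $\theta$. The claim therefore extends to $\theta\in\pi\ZZ$.
\end{proof}

\begin{thm}\label{flip}
For every profile $b$ and every gap vector $\bm t$, the metrics $g_{b,\bm t}$ and $g_{\check b,\bm t}$ are isospectral.
\end{thm}

\begin{proof}[\bf Proof]
Fix $\lambda\in\RR$ and apply Proposition \ref{hilliso} with $q=-\lambda b$. Each term of \eqref{mult} is the same for $b$ and $\check b$.
\end{proof}

\begin{rem}\label{bloch}
On a torus with $h=0$, the same proof applies to functions $v(x)\ee^{\ii\xi y}$ with arbitrary $\xi$ and $\theta$. Thus the two periodic metrics on $\RR^2$ have the same Bloch eigenvalues at every quasi-momentum.
\end{rem}

\section{Isospectral families}\label{sec4}

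A group of consecutive layers can itself be regarded as one layer. We use this to apply Theorem \ref{flip} on several scales.

Fix $n\ge1$ and positive numbers $a_0,a_1^+,a_1^-,\ldots,a_n^+,a_n^-$. For $\sigma\in\{+,-\}^n$, let $\bm w_0(\sigma)$ be the empty list and define, by concatenation,
\begin{equation}\label{words}
\bm w_i(\sigma)=\big(\bm w_{i-1}(\sigma),\,a_i^{\sigma_i},\,\bm w_{i-1}(\sigma),\,a_i^{-\sigma_i},\,\bm w_{i-1}(\sigma)\big),\qquad
\bm t^\sigma=\big(\bm w_n(\sigma),\,a_0\big).
\end{equation}
The list $\bm w_i(\sigma)$ has $3^i-1$ entries and depends only on $\sigma_1,\ldots,\sigma_i$. By induction, its sum is independent of $\sigma$, and
\begin{equation}\label{reverse}
\text{the reversal of }\bm w_i(\sigma)\text{ is }\bm w_i(-\sigma).
\end{equation}
Thus, for a given thickness $d$, all the $\bm t^\sigma$ are gap vectors with $N=3^n$ and with the same period $L$.

\begin{prop}\label{family}
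Let $b$ be a profile and write $g^\sigma=g_{b,\bm t^\sigma}$.
\begin{enumerate}
\item[\rm(i)] The metrics $g^\sigma$, $\sigma\in\{+,-\}^n$, are mutually isospectral.
\item[\rm(ii)] Assume that $b$ is regular, that $\max b\ne\osc h$, and that the $2n+1$ numbers $a_0,a_i^\pm$ are distinct. If $\sigma\neq\tau$ and the universal covers of $(M,g^\sigma)$ and $(M,g^\tau)$ are isometric, then $\tau=-\sigma$ and $b=\check b$.
\end{enumerate}
\end{prop}

\begin{proof}[\bf Proof]
(i) For $0\le i\le n$, let $B_i(b,\sigma)$ be the profile made of $3^i$ copies of $b$ separated by the gaps $\bm w_i(\sigma)$. Its thickness is independent of $\sigma$. By \eqref{reverse}, its reflection is $B_i(\check b,-\sigma)$.

By \eqref{words}, one period of $f_{b,\bm t^\sigma}-1$ consists of $3^{n-i}$ copies of $B_i(b,\sigma)$, and the gaps between these copies depend only on $\sigma_{i+1},\ldots,\sigma_n$. Apply Theorem \ref{flip} to the profile $B_i(b,\sigma)$. It shows that the spectrum is preserved by the substitution
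\[
\mathcal R_i:\ (b;\sigma_1,\ldots,\sigma_n)\longmapsto(\check b;-\sigma_1,\ldots,-\sigma_i,\sigma_{i+1},\ldots,\sigma_n).
\]
For $1\le i\le n$, the composition $\mathcal R_{i-1}\mathcal R_i$ changes $\sigma_i$ and nothing else. This proves (i).

(ii) Lemma \ref{isom} gives $f_{b,\bm t^\tau}(\pm x+c)=f_{b,\bm t^\sigma}(x)$. Since $b$ is regular, the layers are the components of the set $\{f>1\}$. So $x\mapsto\pm x+c$ maps layers to layers and gaps to gaps.

A gap of length $a_0$ occurs exactly once in each period. Between two consecutive such gaps one reads the list $\bm w_n(\sigma)$ in the first structure and $\bm w_n(\tau)$ in the second. The list $\bm w_n(\sigma)$ determines $\sigma$, because $a_i^{\sigma_i}$ is the first of $a_i^+,a_i^-$ to appear in it. If the sign is $+$, we get $\sigma=\tau$, contrary to assumption. If the sign is $-$, then \eqref{reverse} gives $\sigma=-\tau$, and restriction to one layer gives $b=\check b$.
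\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $(M,g_0)$ be a flat two-torus, a flat Klein bottle, or a flat annulus or M\"obius band with geodesic boundary. For every integer $K\ge2$, every $C^\infty$ neighborhood of $g_0$ contains smooth metrics $g_1,\ldots,g_K$, conformal to $g_0$, such that:
\begin{enumerate}
\item[\rm(i)] $g_1,\ldots,g_K$ are mutually isospectral;
\item[\rm(ii)] their universal covers are pairwise non-isometric. In particular, no two of the surfaces $(M,g_i)$ are isometric or have a common Riemannian cover.
\end{enumerate}
If $M$ is a torus, the metrics are invariant under a free action of the circle.
\end{thm}

\begin{proof}[\bf Proof]
Write $(M,g_0)$ in the form \eqref{surface} and take $h=0$. Choose $n$ with $2^n\ge K$, distinct positive numbers $a_0,a_i^\pm$, and $d>0$. Multiply these lengths by a common factor so that the period is $L$. Let $b_0$ be a regular profile of thickness $d$ with $b_0\ne\check b_0$, and put $b=\varepsilon b_0$.

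For every $\varepsilon>0$, the $2^n$ metrics $g^\sigma$ satisfy (i) and (ii) by Proposition \ref{family}. They converge to $g_0$ in $C^\infty$ as $\varepsilon\to0$. On a torus, they are invariant under the translations in $y$, which form a free circle action.
\end{proof}

The pair \eqref{example} is the case $n=1$, $d=1$, $L=9$, with gap vectors $(1,2,3)$ and $(2,1,3)$. The rotational symmetry can also be removed.

\begin{cor}\label{liouville}
Let $F$ be a circle, $\varphi$ the identity, and $h\geq0$ smooth and non-constant. Every $C^\infty$ neighborhood of $(1+h(y))g_0$ contains arbitrarily large families of isospectral Liouville metrics which have pairwise non-isometric universal covers and no nonzero Killing field.
\end{cor}

\begin{proof}[\bf Proof]
Repeat the preceding proof with this $h$, taking $\varepsilon$ so small that $\max b<\osc h$. By Lemma \ref{isom} with $f_1=f_2=f_{b,\bm t^\sigma}$, a one-parameter group of isometries of the universal cover consists of translations that preserve $f_{b,\bm t^\sigma}$ and $h$. Both functions are non-constant, so the group is trivial.
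\end{proof}

\begin{rem}
Conjecture 1.3 of \cite{HKLV} asserts that each Liouville metric has a $C^r$ ball, of some radius $\delta>0$, in which every metric isospectral to it is isometric to it. Theorem \ref{main} shows that the corresponding global statement is false, and that $\delta$ has no positive lower bound near a flat metric. It does not refute the conjecture itself, where $\delta$ may depend on the metric.
\end{rem}

\section{Examples and sharpness}\label{sec5}

Throughout this section, $M$ is a torus and $h=0$.

\subsection{Surfaces of revolution}

\begin{cor}
There are arbitrarily large families of isospectral, pairwise non-isometric smooth tori of revolution embedded in the round sphere $S^3$, arbitrarily $C^\infty$-close to the Clifford torus. There are also arbitrarily large such families of immersed tori of revolution in $\RR^3$.
\end{cor}

\begin{proof}[\bf Proof]
Place $N=3^n$ layers of equal thickness on the circle $s\in\RR/2\pi\ZZ$, with gaps $\bm t^\sigma$ built from distinct numbers $a_0,a_i^\pm$. Consider a smooth metric
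\[
A(s)^2\dd s^2+r(s)^2\dd y^2,\qquad y\in\RR/2\pi\ZZ .
\]
Assume that $A=r=1$ in the gaps, and that on each layer $(A,r)$ is a translate of one fixed pair of positive functions with $r>1$. In the coordinate $x=\int(A/r)\,\dd s$, the metric is $r^2(\dd x^2+\dd y^2)$ and the gap lengths are unchanged. So it equals $g_{b,\bm t^\sigma}$, for a regular profile $b$ and a period that are independent of $\sigma$. By Proposition \ref{family}, the choices with $\sigma_1=+$ give $2^{n-1}$ isospectral, pairwise non-isometric metrics. It remains to realize metrics of this form.

Let $\zeta(s)$ vanish in the gaps and equal, on each layer, a translate of one small regular profile with a single interior critical point. With $\phi=\pi/4+\zeta$, the map
\[
(s,y)\mapsto\big(\cos\phi(s)\,\ee^{\ii s},\ \sin\phi(s)\,\ee^{\ii y}\big)\in S^3\subset\CC^2
\]
is an embedding. It tends to the Clifford torus as $\zeta\to0$. Twice its induced metric has the required form, with $A^2=2(\phi'^2+\cos^2\phi)$ and $r^2=2\sin^2\phi$.

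In $\RR^3$, take $r=1+\zeta$. Choose a smooth function $z'$ which is the same on all layers, equals $1$ near the closed gaps and near the maxima of $\zeta$, and has integral zero over the circle. Then $(r(s),z(s))$ is a closed regular curve in the half-plane $r>0$. Rotating it about the $z$-axis gives an immersed torus whose metric has the required form, with $A^2=r'^2+z'^2$.
\end{proof}

\subsection{Structures with two layers}

The pair \eqref{example} has three layers. We now show that moving two identical layers never gives a nontrivial pair. This confirms the expectation stated after \cite[Example 1.6]{HKLV}.

We use Morpurgo's formula for the regularized trace \cite{Morpurgo}; see also \cite{Okikiolu}. Let $g=fg_0$ be a smooth metric of area $\mathcal A$, conformal to a flat metric $g_0$ on the torus, with eigenvalues $\lambda_j$. Then
\begin{equation}\label{morpurgo}
\lim_{s\to1^+}\Big(\sum_{\lambda_j>0}\lambda_j^{-s}-\frac{\mathcal A}{4\pi(s-1)}\Big)
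=c(g_0)\,\mathcal A+\frac1{4\pi}\int_Mf\log f-\frac1{\mathcal A}\int_Mf\,Gf .
\end{equation}
Here the integrals are taken with respect to $g_0$, and $c(g_0)$ depends only on $g_0$. The operator $G$ inverts $-\Delta_{g_0}$ on functions of mean zero and annihilates constants.

\begin{prop}
Let $b\not\equiv0$ be a smooth profile, and let $\bm t=(t_1,t_2)$ and $\bm t'=(t_1',t_2')$ be gap vectors with the same period $L$. Then $g_{b,\bm t}$ and $g_{b,\bm t'}$ are isospectral if and only if $\{t_1,t_2\}=\{t_1',t_2'\}$, in which case they are isometric.
\end{prop}

\begin{proof}[\bf Proof]
If the two sets agree, a translation in $x$ is an isometry. For the converse, let $f=f_{b,\bm t}$. The area and $\int_Mf\log f$ do not depend on $\bm t$. By \eqref{morpurgo}, the spectrum therefore determines
\[
\int_Mf\,Gf=|F|\int_0^L\!\!\int_0^L\Gamma(x-x')\,(f(x)-1)(f(x')-1)\,\dd x\,\dd x'.
\]
Here $\Gamma$ is the $L$-periodic Green function, equal to $(x-L/2)^2/(2L)-L/24$ on $[0,L]$.

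The contribution of each layer with itself is independent of $\bm t$. For $s,s'\in[0,d]$ we have $d+t_1+s-s'\in(0,L)$, and $d+t_1-L/2=(t_1-t_2)/2$. Hence the two layers together contribute
\[
2|F|\int_0^d\!\!\int_0^d\Gamma(d+t_1+s-s')\,b(s)b(s')\,\dd s\,\dd s'
=\frac{|F|}{4L}\Big(\int_0^db\Big)^2(t_1-t_2)^2+C,
\]
with $C$ independent of $\bm t$. The term linear in $s-s'$ has vanished by symmetry. So the spectrum determines $|t_1-t_2|$, while $t_1+t_2=L-2d$ is fixed.
\end{proof}

\subsection{Two-phase membranes with infinitely many layers}

For a measurable density $f$, the equation $-\Delta_{g_0}u=\lambda fu$ describes an inhomogeneous membrane. In this class the construction can be continued through infinitely many scales.

\begin{thm}
On every flat two-torus and for every $\varepsilon>0$, there is a continuum of mutually isospectral densities with values in $\{1,1+\varepsilon\}$, no two of which are congruent up to a null set.
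\end{thm}

\begin{proof}[\bf Proof]
Put $d_i=\frac L4(3^{-i}+6^{-i})$ and $\eta_i=\frac L46^{-i}$, so that $d_0=L/2$ and $d_{i-1}=3d_i+3\eta_i$. Let $\sigma=(\sigma_1,\sigma_2,\ldots)$ be an infinite sequence of signs and let $\mathcal K_0^\sigma=[0,d_0]$. To obtain $\mathcal K_i^\sigma$, replace each interval of $\mathcal K_{i-1}^\sigma$ by three closed subintervals of length $d_i$. These are separated by the gaps $(\eta_i,2\eta_i)$ if $\sigma_i=+$, and by $(2\eta_i,\eta_i)$ if $\sigma_i=-$. Set $\mathcal K^\sigma=\bigcap_n\mathcal K_n^\sigma$ and
\[
f_n^\sigma=1+\varepsilon\chi_{\mathcal K_n^\sigma+L\ZZ}(x),\qquad f^\sigma=1+\varepsilon\chi_{\mathcal K^\sigma+L\ZZ}(x).
\]
For each $n$, the spectrum of $f_n^\sigma$ is independent of $\sigma$. This is Proposition \ref{family}(i) with $b=\varepsilon\chi_{[0,d_n]}$, $a_0=L/2$, $a_i^+=\eta_{n+1-i}$ and $a_i^-=2\eta_{n+1-i}$.

We have $f_n^\sigma\ge f^\sigma\geq1$ and $f_n^\sigma\to f^\sigma$ in $L^2(M)$. The embedding $H^1(M)\subset L^4(M)$ gives numbers $\delta_n\to0$ such that
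\[
0\le\int_M(f_n^\sigma-f^\sigma)|u|^2\le\delta_n\int_M\big(|\nabla u|^2+f^\sigma|u|^2\big),\qquad u\in H^1(M).
\]
By the min--max principle,
\[
\frac{\lambda_j(f^\sigma)}{1+\delta_n(1+\lambda_j(f^\sigma))}\le\lambda_j(f_n^\sigma)\le\lambda_j(f^\sigma).
\]
Letting $n\to\infty$, we see that all the $f^\sigma$ are isospectral.

Each interval of $\mathcal K_i^\sigma$ meets $\mathcal K^\sigma$ in a set of measure $3^{-i}L/4>0$. So the essential support of $f^\sigma-1$ in the plane is $(\mathcal K^\sigma+L\ZZ)\times\RR$. A Euclidean motion carrying this set to the corresponding set for $\tau$ preserves the vertical direction, and so acts on $x$ by $\pm x+c$. It preserves the longest gaps, which have length $L/2$, and therefore maps $\mathcal K^\sigma$ onto a translate of $\mathcal K^\tau$.

The lengths $\eta_i,2\eta_i$ $(i\ge1)$ are all distinct, and $\sigma_i$ records which of $\eta_i,2\eta_i$ occurs first from the left. The mirror image of $\mathcal K^\sigma$ is $\mathcal K^{-\sigma}$. Hence $\tau=\pm\sigma$, and the sequences with $\sigma_1=+$ give the required family.
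\end{proof}

\section{Concluding remarks}\label{sec6}

The tridiagonal reduction of a structure with identical layers does not detect their common orientation. From this we obtained smooth isospectral surfaces of genus one, in families of any finite size and without a common cover. Together with \cite{Buser86,BT,BK}, this shows that every closed orientable surface of positive genus carries isospectral non-isometric metrics.

The argument uses the periodic arrangement of the layers and does not apply to the sphere. Our metrics contain flat pieces, so they are not real analytic. The smooth families are finite, and we do not know whether a closed surface can carry infinitely many smooth, isospectral, pairwise non-isometric metrics.

\end{document}
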